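\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\title[Stretched exponential torsion]
 {Stretched exponential torsion in the cohomology of compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\length}{length}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
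\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\begin{abstract}
 Arithmetic groups of fundamental rank zero are expected to have little torsion in their cohomology.
 We show that this torsion is nevertheless not bounded by any power of the volume, even for cocompact
 groups and constant coefficients. In congruence towers of compact orthogonal and unitary Shimura
 varieties, and of quaternionic hyperbolic manifolds, its order is at least
 $\exp(C\vol^{\alpha}\log\vol)$. The exponent $\alpha$ is explicit and approaches $7/16$ in large
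 dimension. Every prime occurs, and so does every system of Hecke eigenvalues that appears in the
 rational cohomology of low degree.
\end{abstract}

\maketitle

\section{Introduction}

The torsion in the cohomology of an arithmetic lattice in a semi-simple Lie group $G$ is expected to
depend on the fundamental rank $\delta=\rank G-\rank K$, where $K$ is a maximal compact subgroup.
Bergeron and Venkatesh \cite{BV} conjectured that, along towers of congruence subgroups, its order is
exponential in the index if $\delta=1$ and subexponential otherwise. Accordingly, work on lower bounds
has concentrated on $\delta=1$, see for instance \cite{BV,MM,Berland}. For other groups the emphasis
has been on upper bounds \cite{AGN,ABFG,Slutsky} and on vanishing theorems \cite{LanSuh,CS}.

The conjecture leaves open how much torsion there is when $\delta=0$, a case which includes all
Shimura varieties. In the first homology the torsion is at most polynomial in the index under the
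congruence subgroup property \cite[\S5.1]{AGN}. Does a polynomial bound hold in all degrees?
We take constant coefficients and cocompact groups, so that neither the coefficient module nor the
cusps can be the source of the torsion. The purpose of this article is to show that the answer is no.

\subsection{The main result}\label{sec:main}
Let $F\neq\bbQ$ be a totally real number field with a distinguished real place $v_0$. Let $D$ be either
$F$, a totally imaginary quadratic extension of $F$, or a totally definite quaternion algebra over $F$.
We put $d=\dim_F D$ and $\bbK=D\otimes_{F,v_0}\bbR$, so that $\bbK$ is $\bbR$, $\bbC$ or $\bbH$.
Let $(V,h)$ be a hermitian space over $D$ of dimension $m=p+q$, with $p\geq1$. We assume that $h$ has
$p$ negative and $q$ positive squares at $v_0$, that it is positive definite at the other real places,
and that
\begin{equation*}
   p \text{ is even if } d\leq 2 .
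\end{equation*}
The group $\bG=\Res_{F/\bbQ}\SU(V,h)$ is anisotropic and has $\delta=0$. Its non-compact factor, the
dimension $g(m)$ of this factor, and a constant $c$ that we shall need are listed below.
\begin{equation*}
\begin{array}{c|ccc}
 d & 1 & 2 & 4\\ \hline
 \text{factor at } v_0 & \SO(p,q) & \SU(p,q) & \Sp(p,q)\\
 g(m) & m(m-1)/2 & m^2-1 & m(2m+1)\\
 c & q/2 & q & q
\end{array}
\end{equation*}
Fix a $\bbZ$-lattice $\Lambda\subset V$. The principal congruence subgroup $\Gamma(N)$ consists of the
elements of $\bG(\bbQ)$ which preserve $\Lambda$ and act trivially on $\Lambda/N\Lambda$.
We write $T^i(\Gamma)$ for the torsion subgroup of $H^i(\Gamma,\bbZ)$.

\begin{theorem}\label{thm:main}
 Let $r\geq1$ be an integer and let $j$ be an odd integer with $dpr<j<c$. Put
 \begin{equation*}
    \alpha=1-\frac{g(m-r)}{g(m)}.
 \end{equation*}
 There is an integer $M\geq 3$ with the following property. For every finite index subgroup
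 $\Gamma\subseteq\Gamma(M)$ and every prime $\ell$, the groups $\Gamma_k=\Gamma\cap\Gamma(\ell^k)$ satisfy
 \begin{equation*}
    \log\bigl|T^{j+1}(\Gamma_k)\bigr| \gg [\Gamma:\Gamma_k]^{\alpha}\,\log[\Gamma:\Gamma_k]
 \end{equation*}
 as $k$ tends to infinity. Moreover, if $\ell'$ is a prime such that $\ell'=\ell$ or
 $\Gamma\subseteq\Gamma(\ell')$, then
 \begin{equation*}
    \dim_{\bbF_{\ell'}} T^{j+1}(\Gamma_k)\otimes\bbF_{\ell'} \gg [\Gamma:\Gamma_k]^{\alpha}.
 \end{equation*}
\end{theorem}

For $\SO(2,n)$, $\SU(2,n)$ and $\Sp(1,n)$ the best available exponent $\alpha$ tends to $7/16$ as $n$
grows. Since $\Gamma$ may be shrunk, the second assertion can be arranged for any finite set of primes
$\ell'$ at once.

The torsion is produced by an inequality that holds for all cocompact arithmetic groups. Here $\bG$ may
be any connected, anisotropic, semi-simple $\bbQ$-group, and $\Gamma(N)$ is defined by a lattice
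$\Lambda$ in a faithful rational representation. Let $G$ be the identity component of $\bG(\bbR)$, let
$X=G/K$, and put $\nu=(\dim X-\delta)/2$.

\begin{theorem}\label{thm:ineq}
 Let $\Gamma\subseteq\Gamma(N)\cap G$ be a torsion-free subgroup of finite index. For every integer $j$
 with $0\leq j<\nu$ we have
 \begin{equation*}
    \bigl|T^{j+1}(\Gamma)\otimes\bbZ/N\bigr| \geq N^{e_j(\Gamma)},
    \qquad\text{where}\quad e_j(\Gamma)=\sum_{i=0}^{j}(-1)^{j-i+1}\,b_i(\Gamma).
 \end{equation*}
\end{theorem}

The proofs are short and we outline them now. Modulo $N$, the group $\Gamma$ cannot tell the constant
coefficient module from a module of regular highest weight, and the latter has no rational cohomology
below degree $\nu$. A comparison of truncated Euler characteristics then gives Theorem~\ref{thm:ineq}.
To exploit it we need the Betti numbers of one parity to outweigh those of the other.
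For the groups in Theorem~\ref{thm:main} the odd Betti numbers vanish below degree $c$, by the
classification of Vogan and Zuckerman. The even ones are large for a geometric reason. A component of
the fixed set of an involution breaks up into about $[\Gamma:\Gamma_k]^\alpha$ disjoint pieces in the
$k$-th cover, and an Euler class shows that these pieces are homologically independent.

In Section~\ref{sec:applications} we spell out the result for Shimura varieties and for quaternionic
hyperbolic manifolds. The Betti numbers are estimated in Section~\ref{sec:betti}, and both theorems are
proved in Section~\ref{sec:proof}. In Section~\ref{sec:hecke} we refine the argument so as to keep
track of Hecke eigenvalues (Theorem~\ref{thm:hecke}).

\subsection{The role of the odd degrees}
The condition $\delta=0$ does not by itself force any torsion. A product of two compact Shimura curves
has torsion-free cohomology at every torsion-free level of product type. Here $\nu=2$ and
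$e_1=1-b_1$ is negative, so Theorem~\ref{thm:ineq} says nothing. The rational classes of odd degree
take the place of the torsion. For the same reason our method gives no growth for real or complex
hyperbolic manifolds, and it is restricted to the degrees $j<c$.

\subsection{Further comments}
Torsion classes on compact unitary Shimura varieties were constructed by Boyer \cite{Boyer}, and
computations for $\delta\neq1$ are reported in \cite{AGMY}. Lower bounds for mod-$\ell$ Betti numbers
in analytic towers are due to Calegari and Emerton \cite{CE11} and to Kionke \cite{Kionke}, who counts
fixed components by Smith theory. These bounds do not distinguish torsion from rational classes.
To our knowledge, no superpolynomial lower bound was known for the torsion with constant coefficients
in a tower of principal congruence subgroups of a cocompact lattice with $\delta=0$.

The ingredients of the proof have a history. Congruences between different coefficient modules are a
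classical device, see Ash and Stevens \cite{AS}. The vanishing of rational cohomology in large weight is
also the input for the upper bounds of Calegari and Emerton \cite{CE09}. Fixed sets of involutions were
used to construct cohomology classes by Millson and Raghunathan \cite{MR}, and Xue \cite{Xue} obtained
polynomial lower bounds for Betti numbers by counting the lifts of such a cycle.
Proposition~\ref{prop:cycles} is a version of this argument, and we claim no novelty for it. Sharper
estimates for Betti numbers are available from the theta correspondence \cite{CM}.

We do not determine the true rate of growth. Our bounds are compatible with the conjecture of Bergeron
and Venkatesh, and we have no reason to think that the exponent $\alpha$ is optimal.

\subsection{Notation and conventions}
We write $a_k\gg a_k'$ if $a_k\geq Ca_k'$ for some constant $C>0$ and all large $k$, and
$a_k\asymp a_k'$ if this holds in both directions. Constants may depend on everything except $k$.
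The rational Betti numbers of $\Gamma$ are denoted by $b_i(\Gamma)$. A sublattice is \emph{primitive}
if the quotient by it is torsion-free. We use Minkowski's lemma: an integral matrix of finite order
which is congruent to $1$ modulo $3$ is the identity.

\section{Applications}\label{sec:applications}
In the situation of Theorem~\ref{thm:main} the quotients $X_k=\Gamma_k\backslash X$ are closed
aspherical manifolds, and $\vol(X_k)$ is proportional to $[\Gamma:\Gamma_k]$. The corollaries in this
section are the cases $j=dpr+1$ of the theorem.

\subsection{Application 1: Shimura varieties}
Let $d=1$ and $(p,q)=(2,n)$. Then $X_k$ is a smooth projective variety of dimension $n$. If $\Gamma$ is
a congruence subgroup, it is a connected Shimura variety of orthogonal type.

\begin{corollary}\label{cor:orth}
 Let $n\geq7$ and $1\leq r<(n-2)/4$. Then
 \begin{equation*}
    \log\bigl|H^{2r+2}(X_k,\bbZ)_{\mathrm{tors}}\bigr|\gg\vol(X_k)^{\alpha}\log\vol(X_k),
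    \qquad \alpha=\frac{r(2n+3-r)}{(n+1)(n+2)}.
 \end{equation*}
\end{corollary}

The proof gives more than an asymptotic statement. By Theorem~\ref{thm:ineq} and
Proposition~\ref{prop:odd}, the torsion in $H^4(X_k,\bbZ)$ has order at least
$\ell^{k(b_2(X_k)+1)}$ for every $k$. For $k\geq1$ its $\ell$-rank exceeds the Picard number of $X_k$.

\begin{example}
 Let $F=\bbQ(\sqrt2)$ and consider the quadratic form
 \begin{equation*}
    h=-\sqrt2\,(x_1^2+x_2^2)+x_3^2+\dots+x_9^2 .
 \end{equation*}
 The varieties $X_k$ have dimension $7$. The logarithm of the order of the torsion in $H^4(X_k,\bbZ)$
 is $\gg\vol(X_k)^{2/9}\log\vol(X_k)$. We also see that the vanishing of $H^3(X_k,\bbQ)$ has no
 approximate analogue modulo $\ell$, since $\dim H^3(X_k,\bbF_\ell)\gg\vol(X_k)^{2/9}$.
\end{example}

For $d=2$ and $(p,q)=(2,n)$ we obtain Shimura varieties of unitary type. The same estimate holds in
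degree $4r+2$ whenever $4r+1<n$, with the exponent $\alpha=r(2n+4-r)/((n+1)(n+3))$.

\subsection{Application 2: Quaternionic hyperbolic manifolds}
Let $d=4$ and $(p,q)=(1,n)$. The manifolds $X_k$ are negatively curved, and for $n\geq2$ their
fundamental groups have property (T).

\begin{corollary}\label{cor:quat}
 Let $n\geq6$ and $1\leq r<(n-1)/4$. Then
 \begin{equation*}
    \log\bigl|H^{4r+2}(X_k,\bbZ)_{\mathrm{tors}}\bigr|\gg\vol(X_k)^{\alpha}\log\vol(X_k),
    \qquad \alpha=\frac{r(4n+5-2r)}{(n+1)(2n+3)}.
 \end{equation*}
\end{corollary}

In all three families the largest admissible $r$ is asymptotic to $n/4$. Since $g$ is a quadratic
polynomial, $\alpha$ then tends to $1-(3/4)^2=7/16$.

\section{Betti numbers in low degrees}\label{sec:betti}

\subsection{The classification of Vogan and Zuckerman}
We recall the facts from representation theory that will be used. Let $G$ be a connected semi-simple
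linear Lie group, and write $\fg=\fk\oplus\fp$ for the Cartan decomposition of its complexified Lie
algebra. Let $\Gamma\subset G$ be a cocompact lattice and let $U$ be an irreducible finite dimensional
representation of $\fg$ which integrates to $G$. By Matsushima's formula \cite[Ch.~VII]{BW}, the space
$H^i(\Gamma,U)$ is a finite direct sum of spaces $H^i(\fg,K;\pi\otimes U)$ with $\pi$ irreducible
and unitary.

Fix a maximal torus of $K$, with real Lie algebra $\ft_0$. An element $\xi\in\sqrt{-1}\,\ft_0$
determines its centralizer $\fl$ in $\fg$ and the sum $\fu$ of its eigenspaces with positive
eigenvalue. Put
\begin{equation}\label{eq:R}
   R(\xi)=\dim(\fu\cap\fp)=\tfrac12\bigl(\dim\fp-\dim(\fl\cap\fp)\bigr).
\end{equation}
By \cite[Thms.~5.5 and 5.6]{VZ}, if $\pi$ is irreducible and unitary and $H^*(\fg,K;\pi\otimes U)\neq0$,
then there is an element $\xi$ with the following two properties.
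\begin{enumerate}
 \item[(a)] Some extreme weight of $U$ is orthogonal to all roots of $\fl$.
 \item[(b)] $H^i(\fg,K;\pi\otimes U)\cong H^{i-R(\xi)}(\fl,\fl\cap\fk;\bbC)$ for all $i$.
\end{enumerate}

In the rest of this section $\bG$ is one of the groups of Section~\ref{sec:main}, and $G$ is the
identity component of $\bG(\bbR)$.

\begin{proposition}\label{prop:odd}
 Let $\Gamma\subset G$ be a cocompact lattice. Then $b_i(\Gamma)=0$ for all odd $i<c$.
\end{proposition}
\begin{proof}
 We apply (b) with $U=\bbC$. Since $\delta=0$, the Cartan involution is conjugation by an element of
 the maximal torus of $K$, and $\ft_0\subset\fl\cap\fk$. This element acts by $(-1)^i$ on
 $\bigwedge^i(\fl\cap\fp)$. Hence $H^*(\fl,\fl\cap\fk;\bbC)$ is concentrated in even degrees, and it
 is enough to show that $R(\xi)$ is even or at least $c$.

 Let $d=1$. Then $\fp=\bbC^p\otimes\bbC^q$. The eigenvalues $x_s$ of $\xi$ on $\bbC^p$ and $y_t$ on
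 $\bbC^q$ form multisets which are invariant under a change of sign, and $R(\xi)$ is the number of pairs
 $(s,t)$ with $x_s+y_t>0$. If all $x_s$ vanish, this number is divisible by the even number $p$.
 Otherwise some $x_s$ is positive. At least $q/2$ of the $y_t$ are non-negative, so $R(\xi)\geq q/2$.

 For $d=4$ we have $\fp=\bbC^{2p}\otimes\bbC^{2q}$. The same argument shows that $R(\xi)$ is divisible
 by $2p$ or at least $q$.

 For $d=2$ the space $\fp$ is the sum of $\Hom(\bbC^p,\bbC^q)$ and its dual. Now $R(\xi)$ is the number
 of pairs $(s,t)$ with $x_s\neq y_t$. If all $x_s$ are equal, it is divisible by $p$. If not, every $y_t$
 differs from some $x_s$, and $R(\xi)\geq q$.
\end{proof}

\subsection{Fixed components of an involution}
We identify $X$ with the space of negative definite $p$-dimensional $\bbK$-subspaces of
$V\otimes_{F,v_0}\bbR$. Let $E$ be the tautological bundle on $X$. Its dual $E^*=\Hom_\bbK(E,\bbK)$ is a
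real vector bundle of rank $dp$, and it has a $G$-invariant orientation. Let $\varepsilon$ be the
$G$-invariant Chern--Weil form representing its Euler class.

Fix an integer $r$ with $1\leq r\leq q/2$. Using an orthogonal basis of $V$, choose a subspace
$W\subset V$ of dimension $r$ on which $h$ is positive definite at all real places. Let $\sigma$ be the
isometry of $V$ which is $-1$ on $W$ and $+1$ on $W^\perp$. A negative subspace is stable under $\sigma$
exactly if it is orthogonal to $W$. So the fixed set of $\sigma$ in $X$ is
\begin{equation*}
   X_W=\{\,z\in X \mid z\perp W\,\},
\end{equation*}
the symmetric space of the subgroup $\bH=\Res_{F/\bbQ}\SU(W^\perp,h)$. The tangent space of $X$ at $z$
is $\Hom_\bbK(z,z^\perp)$. Therefore the normal bundle of $X_W$ is
$\Hom_\bbK(E,W\otimes_{F,v_0}\bbR)\cong(E^*)^{\oplus r}$, equivariantly for $\bH(\bbR)$.

\begin{lemma}\label{lem:level}
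 There is an integer $M\geq3$ such that $\Gamma(M)$ is a torsion-free subgroup of $G$ and such that
 every $\gamma\in\Gamma(M)$ with $\gamma X_W\cap X_W\neq\emptyset$ lies in $\bH(\bbQ)$.
\end{lemma}
\begin{proof}
 The group $\Gamma'=\Gamma(3)\cap\sigma\Gamma(3)\sigma$ is normalized by $\sigma$. It is torsion-free,
 so it acts freely on $X$. As $\Lambda$ and $\sigma\Lambda$ are commensurable, $\Gamma'$ contains
 $\Gamma(M)$ for a suitable multiple $M$ of $3$.

 Let $\gamma\in\Gamma'$ and $z\in\gamma X_W\cap X_W$. Both $\sigma$ and $\gamma\sigma\gamma^{-1}$ fix
 $z$. Their product lies in $\Gamma'$ and is therefore trivial. Thus $\gamma$ commutes with $\sigma$ and
 preserves $W$. The restriction of $\gamma$ to $W$ preserves a totally definite form and the lattice
 $\Lambda\cap W$, so it has finite order. It is trivial modulo $3$ because $\Lambda\cap W$ is primitive
 in $\Lambda$. By Minkowski's lemma it is the identity, and $\gamma\in\bH(\bbQ)$.

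 It remains to achieve $\Gamma(M)\subset G$. For $d=2$ and $d=4$ the group $\bG(\bbR)$ is connected.
 Let $d=1$. Since $\Gamma(3)$ is finitely generated, its spinor norms form a finite subgroup of
 $F^\times/F^{\times2}$. Each non-trivial element of this subgroup is a non-square at some finite place,
 and the kernel of the local spinor norm is open. After replacing $M$ by a multiple, all elements of
 $\Gamma(M)$ have trivial spinor norm. They lift to the spin group, whose group of real points is
 connected.
\end{proof}

\begin{lemma}\label{lem:euler}
 The form $\varepsilon^{q-r}$ restricts to a nowhere vanishing form of top degree on $X_W$.
\end{lemma}
\begin{proof}
 Put $s=q-r$. The space $X_W$ has dimension $dps$ and the form is invariant, so we have to show that it
 is not zero. The compact dual of $X_W$ is the Grassmannian of $p$-planes in $\bbK^{p+s}$, where the
 planes are oriented if $\bbK=\bbR$. At the base point, the curvature forms of the tautological bundles
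 on $X_W$ and on its compact dual differ by a sign. It is thus sufficient to check that
 $(E^*)^{\oplus s}$ has non-zero Euler number on the Grassmannian.

 The last $s$ coordinates of $\bbK^{p+s}$ define a section of this bundle. It vanishes only at the plane
 $\bbK^p\times0$, and it does so transversally. For $\bbK\neq\bbR$ the Euler number is therefore $\pm1$.
 For $\bbK=\bbR$ there are two zeros, one for each orientation of the plane. Reversing the orientation
 of $E$ also reverses that of $E^\perp$. This multiplies the orientation of $(E^*)^{\oplus s}$ by
 $(-1)^s$ and that of the tangent space $\Hom(E,E^\perp)$ by $(-1)^{s+p}$. Since $p$ is even, both zeros
 have the same index and the Euler number is $\pm2$.
\end{proof}

\begin{proposition}\label{prop:cycles}
 Assume $m\geq5$ and let $M$ be as in Lemma~\ref{lem:level}. Let $\Gamma\subseteq\Gamma(M)$ have finite
 index, let $\ell$ be a prime and put $\Gamma_k=\Gamma\cap\Gamma(\ell^k)$. Then
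 $\log[\Gamma:\Gamma_k]\asymp k$ and
 \begin{equation*}
    b_{dpr}(\Gamma_k)\gg[\Gamma:\Gamma_k]^{\alpha},\qquad \alpha=1-\frac{g(m-r)}{g(m)}.
 \end{equation*}
\end{proposition}
\begin{proof}
 Put $\Gamma_W=\Gamma\cap\bH(\bbQ)$. As $\bH$ is anisotropic, $Y=\Gamma_W\backslash X_W$ is a closed
 manifold. By Lemma~\ref{lem:level} it is embedded in the oriented manifold $\Gamma\backslash X$.
 Its normal bundle $(E^*)^{\oplus r}$ is oriented, so $Y$ is oriented too.

 The preimage of $Y$ in the regular cover $X_k=\Gamma_k\backslash X$ is a disjoint union of
 \begin{equation}\label{eq:count}
    n_k=[\Gamma:\Gamma_W\Gamma_k]=\frac{[\Gamma:\Gamma_k]}{[\Gamma_W:\Gamma_W\cap\Gamma_k]}
 \end{equation}
 connected submanifolds $Y_1,\dots,Y_{n_k}$, each of which is a finite cover of $Y$.
 Let $\eta_a\in H^{dpr}(X_k,\bbR)$ be the Poincar\'e dual of $Y_a$. The restriction of $\eta_a$ to $Y_b$
 vanishes for $a\neq b$. Its restriction to $Y_a$ is the Euler class of the normal bundle, that is, the
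 class of $\pm\varepsilon^r$. This class is non-zero, because $r\leq q-r$ and
 $\int_{Y_a}\varepsilon^{q-r}\neq0$ by Lemma~\ref{lem:euler}. Hence the $\eta_a$ are linearly independent
 and $b_{dpr}(\Gamma_k)\geq n_k$.

 We turn to the indices in \eqref{eq:count}. Write $\Lambda_\ell=\Lambda\otimes\bbZ_\ell$. For a
 $\bbQ$-subgroup $\bJ$ of $\bG$, let $J_k$ be the group of elements of
 $\bJ(\bbQ_\ell)\cap\GL(\Lambda_\ell)$ which are trivial modulo $\ell^k$. For large $k$ the exponential
 map identifies $J_k$ with $\ell^k(\Lie\bJ(\bbQ_\ell)\cap\End(\Lambda_\ell))$. It follows that
 \begin{equation*}
    [J_0:J_k]\asymp\ell^{k\dim\bJ}.
 \end{equation*}
 Taking $\bJ=\bH$ we get $[\Gamma_W:\Gamma_W\cap\Gamma_k]\ll\ell^{k\dim\bH}$.
 The simply connected cover of $\bG$ is almost simple over $\bbQ$ and has a non-compact group of real
 points, so it has strong approximation \cite[Thm.~7.12]{PR}. Consequently the closure of $\Gamma$ in
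 $\bG(\bbQ_\ell)$ is open (cf.~\cite[Lemma~1]{Kionke}), and taking $\bJ=\bG$ gives
 $[\Gamma:\Gamma_k]\asymp\ell^{k\dim\bG}$. Altogether
 \begin{equation*}
    n_k\gg\ell^{k(\dim\bG-\dim\bH)}\asymp[\Gamma:\Gamma_k]^{1-\dim\bH/\dim\bG},
 \end{equation*}
 and $\dim\bH/\dim\bG=g(m-r)/g(m)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
We begin in the general setting of Theorem~\ref{thm:ineq}. The first step is to find a coefficient
module which is constant modulo the level and has no rational cohomology in low degrees.

\begin{lemma}\label{lem:L}
 There are a non-zero rational representation $U$ of $\bG$ and a lattice $L\subset U$ with the following
 properties.
 \begin{enumerate}
  \item For all $N$ the group $\Gamma(N)$ preserves $L$ and acts trivially on $L/NL$. Likewise, an element
  of $\bG(\bbQ_\ell)\cap\GL(\Lambda\otimes\bbZ_\ell)$ which is trivial modulo $\ell^a$ preserves
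  $L\otimes\bbZ_\ell$ and acts trivially on $L/\ell^aL$.
  \item $H^i(\Gamma,U)=0$ for all $i<\nu$ and all arithmetic subgroups $\Gamma\subset\bG(\bbQ)\cap G$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Let $\fg_\bbQ$ be the Lie algebra of $\bG$ and let $u$ be the number of positive roots of $\fg$.
 Let $U_\bbC\subseteq\bigwedge^u\fg$ be the span of the lines $\bigwedge^u\fn$, where $\fn$ runs through
 the nilradicals of all Borel subalgebras. This is the span of the orbit of a highest weight vector, so
 it is irreducible. Its highest weight is the sum $2\rho$ of the positive roots. The subspace $U_\bbC$ is
 stable under all automorphisms of the field $\bbC$, hence it is the complexification of a
 subrepresentation $U\subseteq\bigwedge^u\fg_\bbQ$.

 Put $\fg_\bbZ=\fg_\bbQ\cap\End(\Lambda)$ and $L=U\cap\bigwedge^u\fg_\bbZ$. An element which is trivial
 modulo $N$ on $\Lambda$ is trivial modulo $N$ on $\End(\Lambda)$. This property passes to stable
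 primitive sublattices and to exterior powers. The same holds over $\bbZ_\ell$, and (1) follows.

 Every extreme weight of $U_\bbC$ is conjugate to $2\rho$ and is orthogonal to no root. So in
 property (a) of Section~\ref{sec:betti} the algebra $\fl$ has no roots. It is then the centralizer of
 $\ft_0$, a fundamental Cartan subalgebra, and $\dim(\fl\cap\fp)=\delta$. By \eqref{eq:R} we have
 $R(\xi)=\nu$, and (2) follows from (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
 Let $A$ be a $\Gamma$-module which is free of finite rank over $\bbZ$. The groups $H^i(\Gamma,A)$ are
 finitely generated, since $\Gamma\backslash X$ is a closed manifold. Let $b_i(A)$ be the rank of
 $H^i(\Gamma,A)$, let $T^i(A)$ be its torsion subgroup, and put $\tau_i(A)=|T^i(A)\otimes\bbZ/N|$.
 The number $\tau_i(A)$ is also the order of the $N$-torsion of $H^i(\Gamma,A)$. Note that
 $\tau_0(A)=1$. The exact sequence
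 \begin{equation}\label{eq:bockstein}
    0\longrightarrow H^i(\Gamma,A)\otimes\bbZ/N\longrightarrow H^i(\Gamma,A/NA)
     \longrightarrow H^{i+1}(\Gamma,A)[N]\longrightarrow0
 \end{equation}
 gives
 \begin{equation*}
    |H^i(\Gamma,A/NA)|=N^{b_i(A)}\,\tau_i(A)\,\tau_{i+1}(A).
 \end{equation*}
 In the alternating product of these identities all torsion terms but the last one cancel:
 \begin{equation}\label{eq:alternating}
    \prod_{i=0}^{j}|H^i(\Gamma,A/NA)|^{(-1)^{j-i}}
      =\tau_{j+1}(A)\prod_{i=0}^{j}N^{(-1)^{j-i}b_i(A)}.
 \end{equation}
 For $A=\bbZ$ the right hand side is $\tau_{j+1}(\bbZ)N^{-e_j(\Gamma)}$. For the lattice $L$ of
 Lemma~\ref{lem:L} it is $\tau_{j+1}(L)$, because $j<\nu$. The $\Gamma$-module $L/NL$ is a direct sum of
 $\rank L$ copies of $\bbZ/N$. So the left hand side of \eqref{eq:alternating} for $L$ is the
 $(\rank L)$-th power of the left hand side for $\bbZ$. We conclude that
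 \begin{equation*}
    \bigl(\tau_{j+1}(\bbZ)\,N^{-e_j(\Gamma)}\bigr)^{\rank L}=\tau_{j+1}(L)\geq1 .\qedhere
 \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 We have $dp\geq2$ and $dpr<j<c\leq q$. In particular $r\leq q/2$ and $m\geq5$, so
 Proposition~\ref{prop:cycles} is available. Choose $M$ as in Lemma~\ref{lem:level}.
 Since $\nu=dpq/2\geq q>j$, Theorem~\ref{thm:ineq} applies to the groups $\Gamma_k$ in degree $j$.

 As $j$ is odd, the even Betti numbers enter $e_j$ with a positive sign. The odd ones vanish by
 Proposition~\ref{prop:odd}. The degree $dpr$ is even and smaller than $j$, so
 Proposition~\ref{prop:cycles} yields
 \begin{equation*}
    e_j(\Gamma_k)=\sum_{i<j,\ i\text{ even}}b_i(\Gamma_k)\;\geq\; b_{dpr}(\Gamma_k)
       \gg[\Gamma:\Gamma_k]^\alpha .
 \end{equation*}
 Theorem~\ref{thm:ineq} with $N=\ell^k$ now gives
 \begin{equation*}
    \log|T^{j+1}(\Gamma_k)|\geq e_j(\Gamma_k)\,k\log\ell
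      \gg[\Gamma:\Gamma_k]^\alpha\log[\Gamma:\Gamma_k].
 \end{equation*}
 Finally, for $\ell'$ as in the statement we have $\Gamma_k\subseteq\Gamma(\ell')$ for all $k\geq1$.
 Theorem~\ref{thm:ineq} with $N=\ell'$ shows that $T^{j+1}(\Gamma_k)\otimes\bbF_{\ell'}$ has dimension
 at least $e_j(\Gamma_k)$.
\end{proof}

\section{Hecke eigenvalues of the torsion classes}\label{sec:hecke}
One may ask which systems of Hecke eigenvalues occur in the torsion that we have found. The argument of
Section~\ref{sec:proof} is compatible with the Hecke action, and it shows that the low degree rational
classes all leave a trace there.

Let $\bG$ be as in Section~\ref{sec:main}, let $\ell$ be a prime and let $a\geq1$. Let
$K_f=\prod_vK_v$ be a neat compact open subgroup of $\bG(\bbA_f)$. We assume that $K_\ell$ preserves
$\Lambda\otimes\bbZ_\ell$ and acts trivially on $\Lambda/\ell^a\Lambda$. The manifold
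\begin{equation*}
   Z=\bG(\bbQ)\backslash\bG(\bbA)/KK_f
\end{equation*}
is a finite disjoint union of quotients of $X$ by torsion-free arithmetic subgroups of $G$. Choose a
finite set of primes $S$ containing $\ell$ such that $K_v$ is hyperspecial for $v\notin S$. Let $\bbT$
be the commutative $\bbZ_\ell$-algebra of spherical Hecke operators away from $S$. Every continuous
$K_\ell$-module $A$ which is finitely generated over $\bbZ_\ell$ defines a local system on $Z$.
The groups $H^i(Z,A)$ are $\bbT$-modules, functorially in $A$ and compatibly with long exact sequences.

\begin{theorem}\label{thm:hecke}
 Let $j<c$ be a positive odd integer and let $\fm$ be a maximal ideal of $\bbT$ containing $\ell$.
 Let $T$ be the torsion submodule of $H^{j+1}(Z,\bbZ_\ell)_\fm$. Then
 \begin{equation*}
    \length_{\bbZ_\ell}(T/\ell^aT)\;\geq\; a\sum_{i<j}\rank_{\bbZ_\ell}H^i(Z,\bbZ_\ell)_\fm .
 \end{equation*}
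 In particular, if $\fm$ occurs in the rational cohomology of $Z$ in some degree below $j$, then it occurs
 in the torsion of $H^{j+1}(Z,\bbZ_\ell)$.
\end{theorem}
\begin{proof}
 Let $A$ be $\bbZ_\ell$ or $L\otimes\bbZ_\ell$, with $L$ as in Lemma~\ref{lem:L}. The analogue of
 \eqref{eq:bockstein} for $Z$ and $N=\ell^a$ is an exact sequence of $\bbT$-modules. They are finitely
 generated over $\bbZ_\ell$, so their localizations at $\fm$ are direct summands. Hence
 \eqref{eq:alternating} holds for the localized cohomology groups.

 By Lemma~\ref{lem:L}(1), the $K_\ell$-module $L/\ell^aL$ is a direct sum of $\rank L$ copies of
 $\bbZ/\ell^a$. The resulting isomorphisms in cohomology are $\bbT$-linear. Applying
 Lemma~\ref{lem:L}(2) to each component of $Z$, we see that $H^i(Z,L\otimes\bbZ_\ell)$ is finite for
 $i\leq j$. As in the proof of Theorem~\ref{thm:ineq} we obtain
 \begin{equation*}
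    \length_{\bbZ_\ell}(T/\ell^aT)\geq
      a\sum_{i=0}^{j}(-1)^{j-i+1}\rank_{\bbZ_\ell}H^i(Z,\bbZ_\ell)_\fm .
 \end{equation*}
 The terms with $i$ odd vanish by Proposition~\ref{prop:odd}, and the others have a positive sign.
\end{proof}

\end{document}
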